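\documentclass[a4paper,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\Sph{{\mathbb S}}
\def\O{\mathcal O}
\def\D{\mathcal D}
\def\one{{\mathbf 1}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\Tend#1#2{\mathop{\longrightarrow}\limits_{#1\rightarrow#2}}

\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Long range scattering for Hartree equations]{On long range
scattering for Hartree equations: spherically symmetric states of
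finite mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic completeness, in the sense of modified scattering,
for the repulsive Hartree equation with interaction $|x|^{-\gamma}$ on
$\R^n$, $n\ge 3$, in the whole long range regime $0<\gamma\le 1$, under
spherical symmetry. The initial state may be pure or mixed, of infinite
rank, and of any size. It is only assumed to have finite mass: no
weight and no derivative is required. The Schr\"odinger--Poisson system
in three dimensions is included. The proof combines simple Morawetz
estimates, localized in phase space, with the weighted estimates due to
the symmetry.
\end{abstract}
\maketitle

\section{Introduction}

Consider the Hartree equation with a repulsive interaction,
\begin{equation}\label{eq:H}
i\d_t u+\frac12\Delta u=Vu,\quad V=|x|^{-\gamma}\ast|u|^2,\quad
x\in\R^n,\ n\ge3\quad;\quad u_{\mid t=0}=u_0 .
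\end{equation}
For $(n,\gamma)=(3,1)$, this is the Schr\"odinger--Poisson system. When
$2<\gamma<\min(4,n)$, all the solutions of finite energy are
asymptotically free \cite{GVenergy,Nak}. When $\gamma=2$, so are all the
solutions of finite mass (\cite{MXZ} in the radial case, \cite{MMRZ} in
general). For $1<\gamma<2$, scattering in $L^2$ holds if
$u_0\in\Sigma=\{f\in H^1,\ |x|f\in L^2\}$, and for $\gamma\le1$, the free
dynamics is no longer a valid approximation \cite{HT}.

This paper deals with the long range case $0<\gamma\le1$, where
solutions are expected to be free up to a correction of the phase.
Solutions with a prescribed behavior of this type are constructed in
\cite{GO,GV1,GV2}. The converse question, whether a given solution has
such a behavior, is that of \emph{asymptotic completeness}. It has a
positive answer for small data in weighted spaces: see
\cite{HN98,KP,VH,PX} for $\gamma=1$, and \cite{HN01} and the references
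in \cite{KLYY} for $\gamma<1$. Small states of infinite rank are treated
in \cite{NY}, for the Coulomb interaction. For large data, the best
result we know of is the recent theorem of Xie \cite{Xie}: if
$(n,\gamma)=(3,1)$, modified scattering in $L^2$ holds for all
$u_0\in\Sigma$.

Two questions remain. The first one is whether large solutions can be
described when the interaction decays much more slowly than the Coulomb
potential. The second one is whether spatial localization plays any
role. The equation is invariant under
$u\mapsto k^{(n+2-\gamma)/2}u(k^2t,kx)$, so the critical weight is
$|x|^{1-\gamma/2}$, and the mass can be given any value. In $L^2$, or in
the energy space, the small data problem is therefore the same as the
large data problem. We answer both questions under spherical symmetry.
We first state the case where the phase has the usual Dollard form.

\begin{theorem}\label{theo:dollard}
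Let $n\ge3$ and $1/2<\gamma\le1$. For all $u_0\in L^2_{\rm rad}(\R^n)$,
there exists $\varphi\in L^2_{\rm rad}(\R^n)$ such that the solution to
\eqref{eq:H} satisfies
\begin{equation*}
\left\lVert u(t,x)-\frac{1}{t^{n/2}}
\exp\left(i\frac{|x|^2}{2t}-i\int_1^tV\Big(s,\frac{sx}{t}\Big)ds\right)
\varphi\Big(\frac xt\Big)\right\rVert_{L^2(\R^n)}\Tend t{+\infty}0 .
\end{equation*}
\end{theorem}

For $\gamma\le1/2$, the phase is obtained from a Hamilton--Jacobi
equation. In addition, only the density has to be radial in our
argument. We may thus consider a gas of infinitely many particles, with
arbitrary angular momenta.

\begin{notation}
From now on, $u=(u_j)_{j\in\N}$ takes its values in $\ell^2$, and
$|u|^2=\sum_j|u_j|^2$ in \eqref{eq:H}. The density matrix
$\Gamma(t)=\sum_j|u_j(t)\rangle\langle u_j(t)|$ then solves
\begin{equation*}
i\d_t\Gamma=\Big[-\frac12\Delta+V,\Gamma\Big].
\end{equation*}
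Every non-negative trace class operator is the density matrix of some
$u_0\in L^2(\R^n;\ell^2)$. We say that $u_0$ is \emph{spherically
symmetric} if $\Gamma(0)$ commutes with the rotations. A radial scalar
function is the case of rank one. Radial functions are also viewed as
functions of $r=|x|$.
\end{notation}

\begin{theorem}\label{theo:main}
Let $n\ge3$, $0<\gamma\le1$, and let $u_0\in L^2(\R^n;\ell^2)$ be
spherically symmetric. There exist $\varphi\in L^2(\R^n;\ell^2)$ and a
real phase $\Psi(t,r)$, defined for large $t$, such that
\begin{equation}\label{eq:main}
\left\lVert u(t,x)-\frac{e^{i\Psi(t,|x|)}}{t^{n/2}}
\varphi\Big(\frac xt\Big)\right\rVert_{L^2(\R^n;\ell^2)}\Tend t{+\infty}0 .
\end{equation}
The phase is smooth in $r$, and for some $\mu>0$,
\begin{equation}\label{eq:phase}
\begin{aligned}
\Big|\d_r\Psi-\frac rt\Big|+\big|t\d_r^2\Psi-1\big|&\le Ct^{-\mu},\\
\Big|\d_t\Psi+\frac12(\d_r\Psi)^2+V\Big|&\le Ct^{-1-\mu}
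\quad\text{for }r\ge t^{1-\mu}.
\end{aligned}
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:main}
In the setting of Theorem~\ref{theo:main}, let $\Gamma_+$ be the density
matrix of $\varphi$, let $V_+=|x|^{-\gamma}\ast|\varphi|^2$, and let
$\mathcal U(t)f=t^{-n/2}e^{i\Psi(t,|x|)}f(x/t)$. As $t\to+\infty$,
\begin{equation*}
\mathcal U(t)^*\Gamma(t)\,\mathcal U(t)\to\Gamma_+\ \text{in trace norm}
\quad;\quad t^n|u(t,t\,\cdot)|^2\to|\varphi|^2\ \text{in }L^1(\R^n),
\end{equation*}
and for every $\xi>0$,
\begin{equation}\label{eq:leading}
\Psi(t,t\xi)=\frac{t\xi^2}{2}-\big(V_+(\xi)+o(1)\big)\int_1^t\frac{ds}{s^\gamma}.
\end{equation}
\end{corollary}

\begin{remark}
In particular, no part of the mass stays in a region $|x|=o(t)$. This is
the main point of the proof. Without a weight, the pseudo-conformal law
is not available, and waves may keep arriving from infinity at
arbitrarily late times. For spherically symmetric classical plasmas with
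compactly supported data, the large time behavior is described in
\cite{Pan}.
\end{remark}

\begin{remark}
The sign of the interaction matters: the attractive
Schr\"odinger--Poisson system has radial standing waves of every mass.
\end{remark}

\begin{remark}
Our theorems do not contain that of \cite{Xie}, which requires no
symmetry. We do not know whether they hold for non-symmetric data. We
claim no rate of convergence in \eqref{eq:main}, and we do not study the
invertibility of the map $u_0\mapsto\varphi$.
\end{remark}

The strategy comes from the work of Banica, Carles and Duyckaerts
\cite{BCD} on rotationally symmetric manifolds. They reach powers below
the mass-critical one by pairing two facts. The volume of large spheres
yields decaying weights for radial solutions, and a Morawetz estimate
with a single center is then enough to handle large data. Here, the
weights take the form
\begin{equation*}
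\frac{m(t,r)}{r^{1+\gamma}}\lesssim-\d_rV(t,r)\lesssim\frac1{r^{1+\gamma}},
\end{equation*}
where $m(t,r)$ is the mass in the ball of radius $r$. The upper bound
governs the region $r\approx t$, and the lower bound is the density of
the Morawetz estimate. Because of long range effects, one cannot conclude
by a bootstrap on Strichartz norms as in \cite{BCD}. Instead, we regard
\eqref{eq:H} as a linear equation, and at distance $R$ from the origin,
we compare the radial momentum $p$ with $\lambda=R^{-\gamma/2-\eps}$. This
is slightly less than the momentum that the repulsion can provide. Waves
with $p\ge\lambda$ scatter, waves with $p\le-\lambda$ were far away at time
zero, and the remaining ones are controlled by a Morawetz estimate. All
the errors are negative powers of $R$, so they can be summed over dyadic
scales.

Several tools are borrowed from linear scattering theory: positive
commutators for repulsive potentials \cite{Lavine}, the distinction
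between incoming and outgoing states \cite{Enss}, and propagation
observables \cite{SS,DG}. Time averages of virial identities are used for
the Hartree atom in \cite{LL}. A specific difficulty is that the Coulomb
potential of an $L^2$ solution is only Lipschitz continuous, as far as
uniform bounds are concerned, which is too little for the positivity of
our commutators. We recover some regularity on average in time, by means
of Strichartz estimates for wave packets.

Section~\ref{sec:morawetz} contains the weighted estimates and a first
Morawetz inequality. The regularity of the force is studied in
\S\ref{sec:shells}, and the phase space estimates are derived in
\S\ref{sec:phase}. We prove the theorems in \S\ref{sec:CA}, using a
description of the comparison dynamics which is justified in
\S\ref{sec:free}.

\section{Morawetz inequality}\label{sec:morawetz}

We write $\|\cdot\|$ for $L^2$ norms and for operator norms on $L^2$.
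Implicit constants may depend on $n$, $\gamma$, $\|u_0\|$ and on fixed
cut-off functions.

Let us recall the Cauchy theory (see \cite{Caz,Castella}). The pair
$(8/3,q)$, with $q=4n/(2n-3)$, is admissible, and H\"older's inequality
gives $\|V\|_{L^\infty}\lesssim\|u\|^2+\|u\|_{L^q}^2$. So the nonlinearity
is estimated in $L^1(I;L^2)$, with a factor $|I|^{1/4}$, by the norm of
$L^\infty(I;L^2)\cap L^{8/3}(I;L^q)$. Strichartz estimates extend to
$\ell^2$-valued functions by Minkowski's inequality. A fixed point
argument and the conservation of mass yield a unique solution
$u\in C(\R;L^2)\cap L^{8/3}_{\rm loc}(\R;L^q)$, and
\begin{equation}\label{eq:Vinfty}
\sup_{t_0\in\R}\|V\|_{L^{4/3}([t_0,t_0+1];L^\infty)}<\infty .
\end{equation}
Hence $-\frac12\Delta+V(t)$ generates a unitary propagator $U(t,s)$, and
$u_j(t)=U(t,0)u_j(0)$. We call \emph{linear solution} any function
$U(t,s)f$ with $f\in L^2(\R^n)$.

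If $\widetilde u_0$ has the same density matrix as $u_0$, then
$U(t,0)\widetilde u_0$ has the same density as $u(t)$, so it solves
\eqref{eq:H}. Choose for $\widetilde u_0$ a rotation of $u_0$. Uniqueness
shows that $|u(t)|^2$ and $V(t)$ are radial for all time when $u_0$ is
spherically symmetric, which we assume from now on. Set
\begin{equation*}
m(t,r)=\int_{|x|\le r}|u(t,x)|^2dx,\qquad F=-\d_rV .
\end{equation*}
We refer to $(n,\gamma)=(3,1)$ as the \emph{Coulomb case}, and set
$\alpha=0$ in that case. If $\gamma=1$ and $n\ge4$, we set $\alpha=1/2$.
If $\gamma<1$, we fix $\alpha$ with $\max(0,1-2\gamma)<\alpha<1-\gamma$.
In all cases,
\begin{equation}\label{eq:alpha}
\alpha>1-2\gamma .
\end{equation}

\begin{lemma}[Weighted estimates]\label{lem:weight}
For $t\in\R$ and $0<r<r'$,
\begin{gather}
0\le V(t,r)\lesssim r^{-\gamma},\qquad
\frac{m(t,r)}{r^{1+\gamma}}\lesssim F(t,r)\le\frac{n-2}{r}V(t,r),
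\label{eq:weight}\\
|F(t,r)-F(t,r')|\lesssim (r'-r)^\alpha\, r^{-1-\gamma-\alpha}.\label{eq:holder}
\end{gather}
\end{lemma}

\begin{proof}
For $0\le\beta<n-1$, the mean of $|x-y|^{-\beta}$ over a sphere $|y|=s$ is
$\O(|x|^{-\beta})$, uniformly in $s$. This gives the bound on $V$.

Let $V_s$ be the potential of the unit mass spread uniformly over this
sphere. Since $\gamma\le n-2$, $V_s$ is superharmonic, so it is a positive
concave function of $r^{2-n}\in\,]0,\infty[$. Such a function is
non-decreasing, and its quotient by the variable is non-increasing. This
means $0\le-r\d_rV_s\le(n-2)V_s$. Moreover, for $s<r$,
\begin{equation*}
-\d_rV_s(r)=\frac{\gamma}{|\Sph^{n-1}|}\int_{\Sph^{n-1}}
\frac{r-s\omega_1}{|re_1-s\omega|^{\gamma+2}}\,d\omega
\ge\frac{\gamma r}{(2r)^{\gamma+2}} .
\end{equation*}
Integrating against $d_sm(t,s)$, we get \eqref{eq:weight}.

In the Coulomb case, $F=m/r^2$ by Newton's theorem, and \eqref{eq:holder}
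is clear. Otherwise, $1+\gamma+\alpha<n-1$. With $K=\nabla|x|^{-\gamma}$,
we then take spherical means in $y$ of the inequality
\begin{equation*}
|K(x-y)-K(x'-y)|\lesssim|x-x'|^\alpha
\big(|x-y|^{-1-\gamma-\alpha}+|x'-y|^{-1-\gamma-\alpha}\big),
\end{equation*}
for $x=re_1$ and $x'=r'e_1$.
\end{proof}

The usual Morawetz inequality requires half a derivative. To work in
$L^2$, we truncate in frequency, in the spirit of \cite{CKSTT}.

\begin{lemma}[Morawetz inequality in $L^2$]\label{lem:local}
For every linear solution $z$ and every $\rho>0$,
\begin{equation*}
\frac1T\int_0^T\int_{|x|\le\rho}|z(t,x)|^2dx\,dt\Tend T{+\infty}0 .
\end{equation*}
\end{lemma}

\begin{proof}
Assume $\|z\|=1$. Constants may depend on $\rho$. The function
$a=(\rho^2+|x|^2)^{1/2}$ is convex, $|\nabla a|\lesssim\min(1,|x|)$,
$\Delta a\lesssim1$, and
\begin{equation*}
-\Delta^2a=\frac{(n-1)(n-3)}{a^3}+\frac{6(n-3)\rho^2}{a^5}+\frac{15\rho^4}{a^7}>0 .
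\end{equation*}
For $N\ge2$, let $P$ be the convolution with a standard mollifier
supported in $|x|\le1/N$. Then $v=Pz$ solves
$i\d_tv+\frac12\Delta v=Vv+e$, with $e=[P,V]z$. The virial identity reads
\begin{multline*}
\frac d{dt}\IM\int\overline v\,\nabla a\cdot\nabla v
=\int\nabla^2a(\nabla v,\nabla\overline v)
+\int\Big(F\d_ra-\frac14\Delta^2a\Big)|v|^2+\mathcal E,\\
|\mathcal E|\le\int|e|\big(2|\nabla a||\nabla v|+|v|\Delta a\big).
\end{multline*}
Note that $0\le F\d_ra\lesssim\|V\|_{L^\infty}$. Since
$\|\nabla v\|\lesssim N$, we obtain
\begin{equation}\label{eq:morN}
\int_0^T\int_{|x|\le\rho}|v|^2\lesssim N+\int_0^T|\mathcal E|\,dt .
\end{equation}

Let $|x-y|\le1/N$. By \eqref{eq:weight},
\begin{equation*}
|V(t,x)-V(t,y)|\lesssim\|V(t)\|_{L^\infty}\min\Big(1,\frac1{N|x|}\Big),
\end{equation*}
and the left hand side is also $\O(N^{-1}|x|^{-1-\gamma})$ if $|x|\ge1$.
Fix $A\ge1+\rho$, and $\zeta\in C_0^\infty$ equal to one on $|x|\le A+1$.
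The region $|x|\ge A$ contributes $\O(A^{-1-\gamma})$ to $\mathcal E$. By
Hardy's inequality in $H^{1/2}$, the contribution of $|x|\le A$ is
controlled by
\begin{multline*}
\|V\|_{L^\infty}\left(\frac1N\|\nabla v\|_{L^2(|x|\le A)}
+\Big\|\min\Big(1,\frac1{N|x|}\Big)v\Big\|_{L^2(|x|\le A)}\right)\\
\lesssim\|V\|_{L^\infty}\min\big(1,N^{-1/2}\|\zeta z\|_{H^{1/2}}\big).
\end{multline*}
On an interval $I$ of length one, $Vz$ is bounded in $L^1(I;L^2)$. The
local smoothing estimate for the free group \cite{CS} and Duhamel's formula
give $\|\zeta z\|_{L^2(I;H^{1/2})}\le C_A$. Using $\min(1,y)\le y^{1/2}$
and \eqref{eq:Vinfty}, we find
\begin{equation*}
\int_I|\mathcal E|\,dt\lesssim A^{-1-\gamma}+C_AN^{-1/4}
\quad;\quad \int_I\int_{|x|\le\rho}|z-v|^2\le\frac{C_A}{N}.
\end{equation*}
Divide \eqref{eq:morN} by $T$, and let $T$, $N$ and $A$ go to infinity, in
this order.
\end{proof}

\section{Regularity of the force}\label{sec:shells}

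Let $\kappa=1/60$ in the Coulomb case, and $\kappa=\alpha/4$ otherwise. For
large $R$, set
\begin{equation}\label{eq:param}
\eps=\min\Big(\frac1{40},\frac{\kappa}{3+3/\gamma}\Big),\qquad
\lambda=R^{-\gamma/2-\eps}.
\end{equation}
We measure the relative oscillation of the force over one wavelength by
\begin{equation*}
\Theta_R(t)=\frac1R+R^{1+\gamma}\sup\Big\{|F(t,r)-F(t,r')|\ ;\
r,r'\ge\frac R{32},\ |r-r'|\le\frac1\lambda\Big\}.
\end{equation*}
By \eqref{eq:weight}, $\Theta_R\lesssim1$.

\begin{lemma}\label{lem:osc}
For large $R$, and every interval $I$ with $|I|\ge R^{1+\gamma/2-\eps}$,
\begin{equation*}
\int_I\Theta_R(t)\,dt\lesssim R^{-\kappa}|I| .
\end{equation*}
\end{lemma}

\begin{proof}
Outside the Coulomb case, this follows from \eqref{eq:holder}, because
$\lambda R\ge R^{1/4}$. Suppose now $(n,\gamma)=(3,1)$, and let
$d=1/\lambda=R^{1/2+\eps}$. From $F=m/r^2$, we get
\begin{equation*}
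\Theta_R(t)\lesssim R^{-1/10}+\sup_{s}\big(m(t,s+d)-m(t,s)\big),
\end{equation*}
where, here and below, $R/32\le s\le R^{21/20}$. By summation over the
components of $u$, it is enough to prove that for every linear solution
$z$ with $\|z\|=1$, radial or not,
\begin{equation}\label{eq:shell}
\frac1{|I|}\int_I\sup_s\int_{s\le|x|\le s+d}|z(t,x)|^2dx\,dt\lesssim R^{-1/60}.
\end{equation}
We use a wave packet decomposition (see \cite{CF}), with unrelated scales
in space and in frequency.

\smallbreak
\noindent\emph{Step 1: decomposition.} Let $\zeta\in C_0^\infty(\R^3)$ be
real, equal to one for $|x|\le2$, and supported in $|x|\le3$. Define
\begin{equation*}
Q_\xi f(x)=\frac1{d^3}\int\zeta\Big(\frac{x-x'}d\Big)e^{i\xi\cdot(x-x')}f(x')\,dx' .
\end{equation*}
Plancherel's formula in $\xi$ yields
\begin{equation}\label{eq:planch}
d^3\int|Q_\xi f(x)|^2d\xi=\frac{(2\pi)^3}{d^3}
\int\zeta\Big(\frac{x-x'}d\Big)^2|f(x')|^2dx' .
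\end{equation}
The same identity holds with $\nabla\zeta$ in place of $\zeta$, so
\begin{equation}\label{eq:bessel}
d^3\int\Big(\|Q_\xi f\|^2+d^2\|(\nabla-i\xi)Q_\xi f\|^2\Big)d\xi\lesssim\|f\|^2 .
\end{equation}
Let $S_s=\{s-d\le|x|\le s+2d\}$. Integrating \eqref{eq:planch} over $S_s$,
\begin{equation}\label{eq:shell2}
\int_{s\le|x|\le s+d}|z|^2\lesssim d^3\int\|Q_\xi z\|_{L^2(S_s)}^2d\xi .
\end{equation}
Let $3d\le L\le R/\sqrt d$ and $\zeta_y(x)=\zeta((x-y)/L)$. On the ball
$B(y,L)$, we have $Q_\xi z=Q_\xi(\zeta_yz)$. Therefore
\begin{equation}\label{eq:shell3}
\|Q_\xi z\|_{L^2(S_s)}^2\lesssim\frac1{L^3}\int_{R/40\le|y|\le2R^{21/20}}
\|Q_\xi(\zeta_yz)\|^2_{L^2(S_s\cap B(y,L))}\,dy .
\end{equation}

\smallbreak
\noindent\emph{Step 2: evolution of the packets.} Let $\tau=dL$. We work on
a time interval of length $\tau$, which we write $[0,\tau]$ after a
translation. Set
\begin{equation*}
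y_t=y+t\xi,\qquad z_{y,\xi}(t)=Q_\xi\big(\zeta_{y_t}z(t)\big),\qquad
J_{y,\xi}=\{t\in[0,\tau]\ ;\ |y_t|\ge R/40\}.
\end{equation*}
By convexity, $J_{y,\xi}$ consists of at most two intervals, each of which
contains $0$ or $\tau$. On this set,
$\big(i\d_t+\frac12\Delta-V(t,y_t)\big)z_{y,\xi}=E_{y,\xi}$, where
\begin{equation*}
E_{y,\xi}=Q_\xi\Big(\big(V-V(t,y_t)\big)\zeta_{y_t}z
+(\nabla-i\xi)\cdot\big(z\nabla\zeta_{y_t}\big)-\frac12z\Delta\zeta_{y_t}\Big).
\end{equation*}
Set $E_{y,\xi}=0$ outside $J_{y,\xi}$, and let $\sigma$ be the measure
$(d/L)^3\,dy\,d\xi$. For fixed $t$, take $(y_t,\xi)$ as new variables, apply
\eqref{eq:bessel}, and integrate in $y_t$. Since $|\nabla V|\lesssim R^{-2}$
on the support of $\zeta_{y_t}$ when $t\in J_{y,\xi}$, we find
\begin{equation*}
\|z_{y,\xi}(t)\|_{L^2(\sigma;L^2)}\lesssim1\quad;\quad
\|E_{y,\xi}(t)\|_{L^2(\sigma;L^2)}\lesssim\frac L{R^2}+\frac1{dL}+\frac1{L^2}
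\lesssim\frac1\tau .
\end{equation*}
Thus $N_{y,\xi}=\|z_{y,\xi}(0)\|+\|z_{y,\xi}(\tau)\|+\|E_{y,\xi}\|_{L^1L^2}$
is bounded in $L^2(\sigma)$. The term $V(t,y_t)$ only changes $z_{y,\xi}$ by
a time dependent phase. So in any orthonormal coordinates
$(x_1,x')\in\R\times\R^2$,
\begin{equation}\label{eq:stri}
\|z_{y,\xi}\|_{L^\infty(J_{y,\xi};L^2)}
+\|z_{y,\xi}\|_{L^4(J_{y,\xi};L^\infty_{x_1}L^2_{x'})}\lesssim N_{y,\xi}.
\end{equation}
We have used the one-dimensional Strichartz estimate $L^4_tL^\infty_{x_1}$,
the unitarity of the free group in $x'$, and Minkowski's inequality.

\smallbreak
\noindent\emph{Step 3: fast packets.} For $|\xi|\ge R^{-1/8}$ in
\eqref{eq:shell2}, we use \eqref{eq:shell3} with $L=R/\sqrt d$, so
$\tau=R^{5/4+\eps/2}$. The point $y_t$ spends a time $\O(R^{21/20+1/8})$ in
the ball of radius $2R^{21/20}$. By the first bound in \eqref{eq:stri},
these frequencies contribute $\O(R^{-3/40})$ to the mean over $[0,\tau]$ of
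the supremum in \eqref{eq:shell}.

\smallbreak
\noindent\emph{Step 4: slow packets.} For $|\xi|\le R^{-1/8}$, we choose
$L=R^{1/30}d$, so $\tau=R^{1/30}d^2$. Let $e$ be the value of $y_t/|y_t|$ at
some time of $J_{y,\xi}$. For $t\in J_{y,\xi}$ and $x\in B(y_t,L)$,
\begin{equation*}
\big||x|-|y_t|-e\cdot(x-y_t)\big|\lesssim\frac{L^2}R+\frac{L\tau|\xi|}{R}
\lesssim d,
\end{equation*}
because $1/15+2\eps\le1/8$. So for every $s$, the set $S_s\cap B(y_t,L)$
lies in a slab of width $\O(d)$ orthogonal to $e$. The second bound in
\eqref{eq:stri} gives
\begin{equation*}
\int_{J_{y,\xi}}\sup_s\|z_{y,\xi}(t)\|^2_{L^2(S_s\cap B(y_t,L))}\,dt
\lesssim d\sqrt\tau\,N_{y,\xi}^2 .
\end{equation*}
These frequencies contribute $\O(d/\sqrt\tau)=\O(R^{-1/60})$ to the mean.

In both steps, $\tau\le|I|$. Covering $I$ by $\O(|I|/\tau)$ intervals of
length $\tau$, we get \eqref{eq:shell}.
\end{proof}

\section{Morawetz inequalities in phase space}\label{sec:phase}

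Fix a normalized spherical harmonic $Y$ of degree $k$. Constants may now
depend on $k$. The propagator $U(t,s)$ preserves the functions
$r^{-(n-1)/2}\psi(r)Y(\omega)$. We identify such a function with
$\psi\in L^2(\R_+)$, extended by zero to $\R$, and we keep the notation
$U(t,s)$. The radial variable is now called $x$, and $p=-i\d_x$. In the
sense of distributions on $\{x>0\}$, linear solutions satisfy
\begin{equation}\label{eq:line}
i\d_t\psi=\Big(\frac{p^2}2+W\Big)\psi,\qquad
W=V+\frac{(n-1)(n-3)+4k(k+n-2)}{8x^2}.
\end{equation}
Let $G=-\d_xW$. For $x\ge1$, Lemma~\ref{lem:weight} gives
\begin{equation}\label{eq:G}
m(t,x)x^{-1-\gamma}\lesssim G(t,x)\lesssim x^{-1-\gamma}.
\end{equation}
On $[R/32,\infty[$, the oscillation of $G(t)$ over distances at most
$1/\lambda$ is $\O(R^{-1-\gamma}\Theta_R(t))$.

\begin{lemma}[Commutators]\label{lem:comm}
Let $f$ be real, with $f'\in C_0^\infty(\R)$, and let $X,\Lambda>0$.\\
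$(1)$ If $h$ is Lipschitz continuous, then
$\|[f(x/X),h(p)]\|\lesssim\|h'\|_{L^\infty}/X$.\\
$(2)$ Let $G_0=-W_0'$ be bounded and continuous on $\R$, with
$|G_0(x)-G_0(y)|\le\delta$ for $|x-y|\le1/\Lambda$. Then
\begin{equation*}
\Big\|i[W_0,f(p/\Lambda)]-\frac1\Lambda G_0f'(p/\Lambda)\Big\|
\lesssim\frac\delta\Lambda\quad;\quad
\|[G_0,f(p/\Lambda)]\|\lesssim\delta .
\end{equation*}
\end{lemma}

\begin{proof}
On the Fourier side, the kernel of the first commutator is bounded by
$C\|h'\|_{L^\infty}|\widehat{f'}(X(\xi-\eta))|$, and $(1)$ follows from
Schur's test.

The operator $f'(p/\Lambda)$ has a kernel $\Lambda K(\Lambda(x-y))$, with $K$
in the Schwartz class. Since $i[x,f(p/\Lambda)]=-\Lambda^{-1}f'(p/\Lambda)$,
the kernel of $i[W_0,f(p/\Lambda)]$ is
\begin{equation}\label{eq:kernel}
K\big(\Lambda(x-y)\big)\int_0^1G_0\big(x+\theta(y-x)\big)d\theta .
\end{equation}
The integral differs from $G_0(x)$ by at most $\delta(1+\Lambda|x-y|)$, and
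Schur's test yields the first bound in $(2)$. For the second one, let $G_1$
be a regularization of $G_0$ at scale $1/\Lambda$. Then $|G_0-G_1|\le\delta$
and $|G_1'|\lesssim\delta\Lambda$. Formula \eqref{eq:kernel}, with $G_1$ in
place of $W_0$, shows that $\|[G_1,f(p/\Lambda)]\|\lesssim\delta$.
\end{proof}

Below, $W$ always stands between two cut-off functions supported in some
half-line $[x_0,\infty[$, with $x_0\ge R/16$. We then apply the lemma with
$G_0(x)=G(t,\max(x,x_0))\ge0$, which leaves $W$ unchanged on this half-line.

Fix a smooth non-decreasing function $\chi$, equal to $0$ for $x\le1/2$ and
to $1$ for $x\ge1$, such that $\sqrt\chi$ and $\sqrt{\chi'}$ are smooth. One
may take $1/\chi=1+\exp\big(\frac1{x-1/2}-\frac1{1-x}\big)$ on $]1/2,1[$. For
$s\ge0$, set
\begin{equation*}
X(s)=\frac{R+\lambda s}8,\qquad
B(s)=\chi\Big(\frac x{X(s)}\Big)\chi\Big(\frac p\lambda\Big)
\chi\Big(\frac x{X(s)}\Big).
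\end{equation*}
We have $0\le B(s)\le\one_{x\ge X(s)/2}$.

\begin{lemma}[Almost monotonicity]\label{lem:mono}
Let $R$ be large, $t\in\R$ and $0\le s_1\le s_2$. Suppose that
$z\in C([s_1,s_2];L^2(\R))$ solves
\begin{equation*}
i\d_sz=\Big(\frac{p^2}2+W(t\pm s)\Big)z\quad\text{in }\{x>X(s)/4\},
\end{equation*}
for one choice of the sign. Then, with $C$ independent of $R,t,s_1,s_2$,
\begin{equation*}
\langle z,Bz\rangle(s_2)\ge\langle z,Bz\rangle(s_1)-CR^{-\eps}\sup_s\|z(s)\|^2 .
\end{equation*}
\end{lemma}

\begin{proof}
We bound $\d_sB+i[p^2/2+W,B]$ from below, as a form on $H^2(\R)$. Write
$c=\chi(x/X)$ and $P=\chi(p/\lambda)$. We have
\begin{equation*}
\d_sc+i\Big[\frac{p^2}2,c\Big]=(\d_xc)\Big(p-\frac{\lambda x}{8X}\Big)
-\frac i2\d_x^2c .
\end{equation*}
Let $h(\xi)=(\xi-\lambda/4)\chi(\xi/\lambda)$, so that $h\ge0$ and
$|h'|\lesssim1$. Since $x\le X$ on the support of $\d_xc$, we can write
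\begin{equation*}
2c\,\d_xc=a_1^2,\qquad
2c\,\d_xc\,\Big(\frac\lambda4-\frac{\lambda x}{8X}\Big)=a_2^2,
\end{equation*}
where $\sqrt X\,a_1$ and $\sqrt{X/\lambda}\,a_2$ are fixed real $C_0^\infty$
functions of $x/X$. By Lemma~\ref{lem:comm}~(1),
\begin{align*}
\d_sB+i\Big[\frac{p^2}2,B\Big]
&=2\RE\left((\d_xc)\Big(h(p)+\Big(\frac\lambda4-\frac{\lambda x}{8X}\Big)P\Big)c\right)
+\O(X^{-2})\\
&=a_1h(p)a_1+a_2Pa_2+\O(X^{-2})\ge-CX^{-2}.
\end{align*}
With $S=\sqrt{\chi'}(p/\lambda)$ and $x_0=X/2$, Lemma~\ref{lem:comm}~(2) gives
\begin{equation*}
i[W,B]=\frac1\lambda\,cSG_0Sc+\O\Big(\frac{\delta(s)}\lambda\Big)
\ge-C\frac{\delta(s)}\lambda,
\end{equation*}
where $\delta(s)=\min\big(R^{-1-\gamma}\Theta_R(t\pm s),X(s)^{-1-\gamma}\big)$.

Let us integrate the errors. First,
$\int_0^\infty X^{-2}ds\lesssim(\lambda R)^{-1}\le R^{-\eps}$. Next, let
$T_1=R^{1+\gamma/2+(1+3/\gamma)\eps}$. By Lemma~\ref{lem:osc} and
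\eqref{eq:param},
\begin{equation*}
\int_0^{T_1}\frac{\delta(s)}\lambda ds\lesssim
\frac{T_1R^{-\kappa}}{\lambda R^{1+\gamma}}
=R^{(2+3/\gamma)\eps-\kappa}\le R^{-\eps}.
\end{equation*}
Finally, since $\lambda T_1=R^{1+3\eps/\gamma}$,
\begin{equation*}
\int_{T_1}^\infty\frac{\delta(s)}\lambda ds\lesssim
\lambda^{-2}(\lambda T_1)^{-\gamma}=R^{-\eps}.
\end{equation*}

To apply these bounds to $z$, we convolve it in $x$ with a compactly
supported mollifier. On the support of $c$, the regularized function solves
the same equation, up to the commutator of $W$ with the mollifier. Since $W$
is bounded on $\{x>X/4\}$, this term goes to zero in $L^1_sL^2_x$ by dominated
convergence. As $B$ is bounded, we may pass to the limit.
\end{proof}

Let $\vartheta\in C_0^\infty(]1/2,2[)$ be real, and such that the functions
$\vartheta_R=\vartheta(\cdot/R)$ satisfy $\sum_{R\in2^\Z}\vartheta_R^2=1$ on
$]0,\infty[$. The next statement is the Morawetz identity for the radial
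momentum, localized at distance $R$.

\begin{lemma}[Localized Morawetz identity]\label{lem:morloc}
Let $f\in C_0^\infty(\R)$ be real, $R$ large, and $\Lambda\ge\lambda$. If
$y,w$ are linear solutions with $\|y\|,\|w\|\lesssim1$, then
\begin{equation*}
\frac d{dt}\big\langle\vartheta_Ry,f(p/\Lambda)\vartheta_Rw\big\rangle
=\frac1\Lambda\big\langle G\vartheta_Ry,f'(p/\Lambda)\vartheta_Rw\big\rangle
+\O\Big(\frac\Lambda R+\frac{\Theta_R(t)}{\Lambda R^{1+\gamma}}\Big).
\end{equation*}
\end{lemma}

\begin{proof}
The operator
$i[p^2/2,\vartheta_R]f(p/\Lambda)=(\vartheta_R'p-\frac i2\vartheta_R'')f(p/\Lambda)$
has norm $\O(\Lambda/R)$, and so has its adjoint. The commutator with $W$ is
given by Lemma~\ref{lem:comm}~(2). The computation is justified by the same
regularization as above.
\end{proof}

\section{Asymptotic completeness}\label{sec:CA}

We stay in the sector of the spherical harmonic $Y$. The following
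proposition is proved in \S\ref{sec:free}, using only Lemma~\ref{lem:weight}.

\begin{proposition}\label{prop:free}
There exist $b\in\,]0,1[$, $T_0>1$, and a real function $\Psi$ on
$[T_0,\infty[\times\R$, independent of $Y$ and satisfying \eqref{eq:phase},
with the following properties. Let
\begin{equation*}
\D(t)g(x)=t^{-1/2}e^{i\Psi(t,x)}g(x/t),
\end{equation*}
and let $\widetilde U(t,s)$ be the propagator of $p^2/2+\chi(x/t^b)W$ on
$L^2(\R)$.\\
$(1)$ For $f\in L^2(\R)$ and $s\ge T_0$, there exists $g\in L^2(\R)$ such that
\begin{equation*}
\|\widetilde U(t,s)f-\D(t)g\|\Tend t{+\infty}0 .
\end{equation*}
$(2)$ For $g\in L^2(\R_+)$, the limit
$\Omega g=\lim_{t\to+\infty}U(0,t)\D(t)g$ exists in $L^2(\R_+)$.\\
$(3)$ There exists $\nu>\gamma/2$, with $\nu>1/2$ if $\gamma>1/2$, such that
for fixed $\xi>0$ and large $t$,
\begin{equation*}
\frac d{dt}\Big(\Psi(t,t\xi)-\frac{t\xi^2}2\Big)=-V(t,t\xi)
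+\O\big(t^{-2\nu}+t^{-1-\mu}\big).
\end{equation*}
\end{proposition}

The operator $\Omega$ is an isometry, so its range is closed. We call a real
function $\beta$ with $\beta'\in C_0^\infty(\R)$ \emph{outgoing} if it is
supported in $[1,\infty[$, and \emph{incoming} if it is supported in
$]-\infty,-1]$.

\begin{lemma}\label{lem:inout}
Let $\beta_+$ be outgoing, $\beta_-$ incoming, and $R$ large. Let $y,w$ be
linear solutions with $\|y\|,\|w\|\lesssim1$. Suppose that $w(0)$ is orthogonal
to the range of $\Omega$, and that $y(0)$ is supported in $[0,R/32]$. Then,
uniformly for $t\ge0$,
\begin{equation*}
\|\beta_+(p/\lambda)\vartheta_Rw(t)\|+\|\beta_-(p/\lambda)\vartheta_Ry(t)\|
\lesssim R^{-\eps/2}.
\end{equation*}
\end{lemma}

\begin{proof}
We argue by duality. Let $h\in L^2(\R)$ with $\|h\|\le1$, and set
$f=\vartheta_R\beta_+(p/\lambda)h$ and $z(s)=U(t+s,t)f$. We have
$\chi(x/X(0))f=f$ and $\chi\beta_+=\beta_+$. So by Lemma~\ref{lem:comm}~(1),
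$\langle f,B(0)f\rangle\ge\|f\|^2-C/(\lambda R)$. Lemma~\ref{lem:mono} yields
\begin{equation}\label{eq:stay}
\langle z,Bz\rangle(s)\ge\|f\|^2-CR^{-\eps},\qquad s\ge0 .
\end{equation}
Choose $s_1$ such that $t+s_1\ge T_0$, and $X(s)/4\ge(t+s)^b$ for $s\ge s_1$.
Let
\begin{equation*}
\widetilde z(s)=\widetilde U(t+s,t+s_1)z(s_1).
\end{equation*}
For $s\ge s_1$, the functions $z$ and $\widetilde z$ solve the same equation in
$\{x>X(s)/4\}$. Apply Lemma~\ref{lem:mono} to their sum:
\begin{equation*}
\|z(s)+\widetilde z(s)\|^2\ge4\langle z,Bz\rangle(s_1)-CR^{-\eps}
\ge4\|f\|^2-CR^{-\eps}.
\end{equation*}
Both functions have norm $\|f\|$, so the parallelogram identity gives
$\|z(s)-\widetilde z(s)\|\lesssim R^{-\eps/2}$. Let $g$ be the profile of
$\widetilde z$ from Proposition~\ref{prop:free}~(1), and $g_+=g\one_{x>0}$.
Since $z$ vanishes for $x<0$,
\begin{equation*}
\|U(0,t)f-\Omega g_+\|=\lim_{s\to+\infty}\|z(s)-\D(t+s)g_+\|\lesssim R^{-\eps/2}.
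\end{equation*}
Thus $|\langle f,w(t)\rangle|=|\langle U(0,t)f,w(0)\rangle|\lesssim R^{-\eps/2}$,
which is the first estimate.

Now let $f=\vartheta_R\beta_-(p/\lambda)h$ and $z(s)=\overline{U(t-s,t)f}$. Then
$z$ solves the equation with potential $W(t-s)$, and $z(0)$ has the previous
form, with the outgoing function $\beta_-(-\,\cdot)$. So \eqref{eq:stay} holds
again. At $s=t$, it shows that the mass of $U(0,t)f$ in $[0,R/16]$ is
$\O(R^{-\eps})$. Hence $|\langle f,y(t)\rangle|\lesssim R^{-\eps/2}$.
\end{proof}

We can now sum the localized identities. In the resulting estimate, the factor
$x^{-1-\gamma}$ of the usual Morawetz inequality has been removed.

\begin{lemma}\label{lem:key}
Let $w$ be a linear solution such that $w(0)$ is orthogonal to the range of
$\Omega$. Then
\begin{equation*}
\sup_{T>0}\frac1T\int_0^T\int_{2R_0}^\infty m(t,x)|w(t,x)|^2dx\,dt
\Tend{R_0}{+\infty}0 .
\end{equation*}
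\end{lemma}

\begin{proof}
Assume $\|w\|\le1$. Let $y$ be the linear solution with
$y(0)=w(0)\one_{x\le R_0/32}$. Lemma~\ref{lem:inout} applies to $y$ and $w$, for
all $R\ge R_0$. Fix $T>0$, and distinguish two cases for a dyadic number
$R\ge R_0$.

\smallbreak
\noindent\emph{First case: $R^{1+\gamma/2-\eps/2}\le T$.} Apply
Lemma~\ref{lem:morloc} with $\Lambda=\lambda$, and $f\in C_0^\infty$ such that
$f(\xi)=\xi$ on $[-2,2]$. Integrate in time, multiply by
$\lambda R^{1+\gamma}/T$, and use Lemma~\ref{lem:osc}:
\begin{equation*}
\left|\frac{R^{1+\gamma}}T\int_0^T
\big\langle G\vartheta_Ry,f'(p/\lambda)\vartheta_Rw\big\rangle dt\right|
\lesssim\frac{\lambda R^{1+\gamma}}T+\lambda^2R^\gamma+R^{-\kappa}
\lesssim R^{-\eps/2}.
\end{equation*}
Write $1-f'=\beta_++\beta_-$, with $\beta_+$ outgoing and $\beta_-$ incoming. By
Lemma~\ref{lem:inout} and \eqref{eq:G},
\begin{equation*}
R^{1+\gamma}\big|\big\langle G\vartheta_Ry,\beta_+(p/\lambda)\vartheta_Rw
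\big\rangle\big|\lesssim R^{-\eps/2}.
\end{equation*}
For the incoming part, we move $\beta_-(p/\lambda)$ to the left, and commute it
with $G_0$ by Lemma~\ref{lem:comm}~(2):
\begin{equation*}
R^{1+\gamma}\|\beta_-(p/\lambda)G\vartheta_Ry\|\lesssim R^{-\eps/2}+\Theta_R(t).
\end{equation*}
With Lemma~\ref{lem:osc} once more, we obtain
\begin{equation}\label{eq:near}
\left|\frac1T\int_0^T\big\langle y,R^{1+\gamma}G\vartheta_R^2w\big\rangle dt\right|
\lesssim R^{-\eps/2}.
\end{equation}

\smallbreak
\noindent\emph{Second case: $R^{1+\gamma/2-\eps/2}>T$.} Apply
Lemma~\ref{lem:morloc} to the pair $(y,y)$, with $\Lambda=R^{-\gamma/2}$, and
$f\ge0$ equal to one on $[-2,2]$. The right hand side is $\O(R^{-1-\gamma/2})$,
and $\vartheta_Ry(0)=0$. So for $0\le t\le T$,
\begin{equation*}
\|\one_{|p|\le2\lambda}\vartheta_Ry(t)\|^2
\le\big\langle\vartheta_Ry,f(p/\Lambda)\vartheta_Ry\big\rangle
\lesssim TR^{-1-\gamma/2}\le R^{-\eps/2}.
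\end{equation*}
Write $1=\beta_0+\beta_++\beta_-$, with $\beta_0$ supported in $[-2,2]$, $\beta_+$
outgoing and $\beta_-$ incoming. Together with Lemma~\ref{lem:inout}, this gives
\begin{equation}\label{eq:far}
\big|\big\langle y(t),\vartheta_R^2w(t)\big\rangle\big|\lesssim R^{-\eps/4},
\qquad 0\le t\le T .
\end{equation}

\smallbreak
Let $q(t,x)$ be the sum of the functions $R^{1+\gamma}G\vartheta_R^2$ from the
first case and of the functions $\vartheta_R^2$ from the second case. By
\eqref{eq:G}, and since $m$ is bounded, we have $0\le q\lesssim1$, and
$q\gtrsim m$ for $x\ge2R_0$. Summing \eqref{eq:near} and \eqref{eq:far},
\begin{equation*}
\frac1T\int_0^T\langle w,qw\rangle\,dt\lesssim R_0^{-\eps/4}+\|w-y\|
=R_0^{-\eps/4}+\|w(0)\|_{L^2(x\ge R_0/32)} .
\end{equation*}
The constant is independent of $T$, and the lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
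Expand each $u_j$ in an orthonormal basis of spherical harmonics, and let $\psi$
be one of the components. It is a linear solution, and $|\psi|^2\le\d_xm$. Let
$w$ be the linear solution such that $w(0)$ is the projection of $\psi(0)$ on the
orthogonal complement of the range of $\Omega$. By unitarity,
\begin{equation*}
\|w(0)\|^2=\langle w(t),\psi(t)\rangle\quad\text{for all }t .
\end{equation*}
Let $\delta>0$. The mass of $\psi(t)$ in $\{x\ ;\ m(t,x)\le\delta\}$ is at most
$\delta$. Consider separately this set, the interval $[0,2R_0]$, and the rest of
the half-line:
\begin{equation*}
\|w(0)\|^4\lesssim\delta+\int_0^{2R_0}|\psi(t)|^2dx
+\frac1\delta\int_{2R_0}^\infty m|w(t)|^2dx .
\end{equation*}
Take the mean over $[0,T]$, and let $T\to+\infty$. The second term disappears, by
Lemma~\ref{lem:local}. The third one disappears as $R_0\to+\infty$, by
Lemma~\ref{lem:key}. Since $\delta$ is arbitrary, $w(0)=0$.

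Therefore $\psi(0)=\Omega g$ for some $g\in L^2(\R_+)$. In other words,
\begin{equation*}
\|\psi(t)-\D(t)g\|\Tend t{+\infty}0,\qquad\|g\|=\|\psi(0)\| .
\end{equation*}
The phase is the same for all the components, and
$\|\psi(t)-\D(t)g\|^2\le4\|\psi(0)\|^2$. We sum over $j$ and $Y$ by dominated
convergence, and get \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:dollard} and Corollary~\ref{cor:main}]
If $\gamma>1/2$, the error in Proposition~\ref{prop:free}~(3) is integrable in
time. So for all $\xi>0$,
\begin{equation*}
\Psi(t,t\xi)-\frac{t\xi^2}2+\int_1^tV(s,s\xi)\,ds
\end{equation*}
has a finite limit $\theta(\xi)$. Theorem~\ref{theo:dollard} follows from
\eqref{eq:main} by dominated convergence, with $e^{i\theta}\varphi$ in place of
$\varphi$.

For any $0<\gamma\le1$, \eqref{eq:main} says that $\mathcal U(t)^*u(t)\to\varphi$
in $L^2(\R^n;\ell^2)$. The convergence of the density matrices and of the
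densities follows from the Cauchy--Schwarz inequality. The densities are radial,
so the bound on spherical means used in Lemma~\ref{lem:weight} gives
$t^\gamma V(t,t\xi)\to V_+(\xi)$ for $\xi>0$. Since $2\nu>\gamma$, we get
\eqref{eq:leading} by integrating Proposition~\ref{prop:free}~(3).
\end{proof}

\section{The comparison dynamics}\label{sec:free}

It remains to prove Proposition~\ref{prop:free}. The argument belongs to the
linear theory of potentials which decay in time \cite[Chapter~3]{DG}. It uses a
regularization of the potential as in \cite{Hor}, and modified free waves written
in the position variable as in \cite{Yaf}. We give the details, which are short in
dimension one.

\smallbreak
\noindent\emph{Regularization.} Let $V^\flat(t)$ be the convolution of
$\chi(x/t^b)V(t,x)$ with an even, compactly supported mollifier at scale
$\sqrt t$. It is continuous in time, together with all its space derivatives. By
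Lemma~\ref{lem:weight}, the derivative of $\chi(x/t^b)V$ is $\O(t^{-b(1+\gamma)})$,
and its H\"older seminorm of order $\alpha$ is $\O(t^{-b(1+\gamma+\alpha)})$. By
\eqref{eq:alpha}, we can choose $b<1$ so close to one that
\begin{equation*}
\frac{1+\alpha}2-b(1+\gamma+\alpha)<-1,\qquad b>\frac12,
\end{equation*}
and that $\nu=b(1+\gamma)-1<1$ satisfies the conditions in $(3)$. For some $\mu$
with $0<\mu\le\min(1/4,\nu,1-b)$, and large $t$, we then have
\begin{equation}\label{eq:flat}
\begin{gathered}
|\chi(x/t^b)V-V^\flat|+|\chi(x/t^b)W-V^\flat|\lesssim t^{-1-\mu},\\
|\d_xV^\flat|\lesssim t^{-1-\nu},\qquad
|\d_x^jV^\flat|\lesssim t^{-1-\mu-j/2}\quad(j\ge2).
\end{gathered}
\end{equation}

\smallbreak
\noindent\emph{The phase.} We solve
\begin{equation}\label{eq:HJ}
\d_t\Psi+\frac12(\d_x\Psi)^2+V^\flat=0\quad;\quad\Psi(T_0,x)=\frac{x^2}{2T_0}
\end{equation}
by the method of characteristics. Let $x(t,\eta)$ solve $\ddot x=-\d_xV^\flat(t,x)$,
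with $x(T_0)=T_0\eta$ and $\dot x(T_0)=\eta$. The Jacobian $J=\d_\eta x$ satisfies
$\ddot J=\O(t^{-2-\mu})J$, with $J(T_0)=T_0$ and $\dot J(T_0)=1$. If $T_0$ is
large, a continuity argument gives $t/2\le J\le2t$ for all $t\ge T_0$. So
\eqref{eq:HJ} has a global solution, smooth in $x$.

Integrating $\frac d{dt}(t\dot x-x)=t\ddot x$ and $\frac d{dt}(t\dot J-J)=t\ddot J$,
we find
\begin{equation}\label{eq:char}
\dot x-\frac xt=\O(t^{-\nu}),\qquad\dot J-\frac Jt=\O(t^{-\mu}).
\end{equation}
Thus $x(t,\cdot)/t$ converges uniformly, together with its derivative, to a
diffeomorphism $\xi_+$ of $\R$. The velocity $v=\d_x\Psi$ satisfies
\begin{equation}\label{eq:v}
v=\frac xt+\O(t^{-\nu}),\qquad v_x=\frac{\dot J}J=\frac1t+\O(t^{-1-\mu}).
\end{equation}
With \eqref{eq:flat} and \eqref{eq:HJ}, this proves \eqref{eq:phase}. It also
proves $(3)$, because
\begin{equation*}
\frac d{dt}\Big(\Psi(t,t\xi)-\frac{t\xi^2}2\Big)
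=-\frac12\big(v(t,t\xi)-\xi\big)^2-V^\flat(t,t\xi).
\end{equation*}
The next two derivatives of $v$ vanish at $t=T_0$, and solve
\begin{align*}
(\d_t+v\d_x)v_{xx}&=-3v_xv_{xx}-\d_x^3V^\flat,\\
(\d_t+v\d_x)v_{xxx}&=-4v_xv_{xxx}-3v_{xx}^2-\d_x^4V^\flat .
\end{align*}
By \eqref{eq:v}, the integrating factors are comparable to $t^3$ and $t^4$. Hence
\begin{equation}\label{eq:vxx}
|v_{xx}|\lesssim t^{-3/2-\mu},\qquad|v_{xxx}|\lesssim t^{-2-\mu}.
\end{equation}

\smallbreak
\noindent\emph{The amplitude.} For $\iota\in\{0,1\}$, consider
\begin{equation}\label{eq:A}
\d_tA+vA_x+\frac12v_xA=\iota\,\frac i2A_{xx}.
\end{equation}
For $\iota=1$, this means that $e^{i\Psi}A$ solves the Schr\"odinger equation with
potential $V^\flat$. For $\iota=0$, the solutions are given by
$A(t,x(t,\eta))=J^{-1/2}a(\eta)$. By \eqref{eq:char}, they satisfy
\begin{equation}\label{eq:transport}
\|e^{i\Psi}A(t)-\D(t)g\|\Tend t{+\infty}0,\quad\text{where }
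g(\xi_+(\eta))\sqrt{\xi_+'(\eta)}=a(\eta).
\end{equation}
Both flows are unitary on $L^2(\R)$, and preserve the Schwartz class. For Schwartz
data, differentiation of \eqref{eq:A} gives in both cases
\begin{align*}
\frac d{dt}\|A_x\|&\le-(\inf v_x)\|A_x\|+\frac12\|v_{xx}\|_{L^\infty}\|A\|,\\
\frac d{dt}\|A_{xx}\|&\le-2(\inf v_x)\|A_{xx}\|+2\|v_{xx}\|_{L^\infty}\|A_x\|
+\frac12\|v_{xxx}\|_{L^\infty}\|A\| .
\end{align*}
From \eqref{eq:v} and \eqref{eq:vxx}, we get $\|A_x\|=\O(t^{-1/2-\mu})$, and then
\begin{equation}\label{eq:Axx}
\|A_{xx}(t)\|=\O(t^{-1-\mu}).
\end{equation}

\smallbreak
\noindent\emph{Proof of $(1)$.} By \eqref{eq:flat} and Duhamel's formula,
$\widetilde U(t,s)f$ is asymptotic in $L^2$ to $e^{i\Psi}A$, for some solution $A$
of \eqref{eq:A} with $\iota=1$. For Schwartz data, the right hand side of
\eqref{eq:A} is in $L^1_tL^2_x$ by \eqref{eq:Axx}, so $A$ is asymptotic to a
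solution with $\iota=0$. This extends to all data in $L^2$, by unitarity and
density. We conclude with \eqref{eq:transport}.

\smallbreak
\noindent\emph{Proof of $(2)$.} Take $\iota=0$, and $a\in C_0^\infty$ supported in
$\{\xi_+>0\}$. The corresponding profiles $g$ are dense in $L^2(\R_+)$. For large
$t$, $A(t)$ is supported in an interval $[ct,Ct]$ with $c>0$, where
$\chi(x/t^b)=1$. So $e^{i\Psi}A$ defines a function in
$C_0^\infty(\R^n\setminus\{0\})$, and
\begin{equation*}
\Big(i\d_t-\frac{p^2}2-W\Big)\big(e^{i\Psi}A\big)
=e^{i\Psi}\Big(\frac12A_{xx}+(V^\flat-W)A\Big).
\end{equation*}
The $L^2$ norm of the right hand side is $\O(t^{-1-\mu})$. Hence
$U(0,t)\big(e^{i\Psi}A(t)\big)$ converges, and by \eqref{eq:transport}, so does
$U(0,t)\D(t)g$. These operators are isometries, so the limit exists for all
$g\in L^2(\R_+)$. Proposition~\ref{prop:free} is proved.

\end{document}
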